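# Optimal quantum simulation of power-law interactions through block sketching

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of gates needed to simulate a lattice Hamiltonian is known when the interactions have finite range. For power-law interactions, the upper and lower bounds have remained polynomially far apart. This paper closes the gap. Consider $n$ qubits in $d$ dimensions with arbitrary two-body couplings that are constant on unit time intervals and bounded by $r^{-\alpha}$ at distance $r$. For $\alpha>d$, simulation for time $t$ to error $\varepsilon$ is shown to take
$$nt\min\{n,\ (n^2t/\varepsilon^2)^{d/(2\alpha-d)}\}$$
gates, up to subpolynomial factors. For $\alpha\le d$, with the usual normalization, the answer is $n^2t$. The upper bound is attained with nearest-neighbor gates, by replacing each dyadic block of the coupling matrix with its leading singular part and a clipped random sketch of the remainder. The lower bound allows arbitrary connectivity and ancillas. The complexity of randomly compiled circuits is also determined.

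**Keywords.** Circuit lower bound, gate complexity, Hamiltonian simulation, long-range interaction, product formula, sketching.

## 1. Introduction

Simulating many-body dynamics is a central application of quantum computers. Many systems of interest, including trapped ions, Rydberg atoms and polar molecules, have interactions that decay only polynomially with distance. General simulation methods include product formulas, qubitization and random compilation; see Lloyd (1996), Low and Chuang (2019) and Campbell (2019). For finite-range interactions, Haah et al. (2021) showed that the gate complexity is $nt$ up to logarithmic factors. Their lower bound uses piecewise constant Hamiltonians, and we work in the same setting.

Place a qubit at each site of $\Lambda=\{1,\dots,L\}^d$, where $L$ is a power of two, and let $n=L^d$. Write $|x-y|$ for the sup distance. Fix $\alpha\ge0$, and put $a=\alpha/d$ and $\kappa=\max\{1,n^{1-a}\}$. For an integer $t\ge1$, let $\mathcal H_\alpha$ be the class of sequences $H=(H_1,\dots,H_t)$ with
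$$H_j=\sum_x h_{j,x}+\sum_{\{x,y\}}h_{j,xy},\qquad \|h_{j,x}\|\le1,\qquad \|h_{j,xy}\|\le\kappa^{-1}|x-y|^{-\alpha}.$$
Each term is Hermitian and acts on the indicated sites. The Kac factor $\kappa$ fixes the unit of time and equals one when $\alpha\ge d$. The target is $U_H=e^{-iH_t}\cdots e^{-iH_1}$.

A *circuit* is a sequence of arbitrary two-qubit channels acting on the system and on any number of ancillas. The ancillas start in $|0\rangle$ and are discarded at the end. Error is measured by $d_\diamond$, half the diamond norm distance. A circuit is *local* if each site carries $O(\log n)$ ancillas and each gate acts within one site or on two neighboring sites.

Let $G$ be the least number such that every $H\in\mathcal H_\alpha$ has a circuit with at most $G$ gates and error at most $\varepsilon$. Define $G_{\rm loc}$ in the same way with local circuits. Throughout, $t$ and $1/\varepsilon$ are at most $n^{C_0}$ for a fixed constant $C_0$.

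Tran et al. (2019) obtained about $nt(nt/\varepsilon)^{2d/(\alpha-d)}$ gates for $\alpha>2d$. Childs et al. (2021) combined truncation with high-order product formulas and improved this to
$$G\le n^{1+o(1)}t\,\min\{n,\ (nt/\varepsilon)^{d/(\alpha-d)}\}\qquad(\alpha>d). \tag{1.1}$$
For $\alpha\le d$ their bound is $n^{2+o(1)}t$ in our units. The bound (1.1) is subquadratic in $n$ only if $\alpha>2d$. Low et al. (2023) gave faster algorithms when the couplings are efficiently computable or have blocks of low rank. Those algorithms do not improve the bound for general couplings.

Less is known about lower bounds. Tran et al. (2021) proved that $\Omega(n)$ gates are necessary. They pointed out that no saturable lower bound was known for power-law systems, and suggested that a better algorithm might exist. Low et al. (2023) proved a nearly quadratic lower bound for couplings without decay. Zlokapa, Allen and Harrow (2026) found the optimal cost in terms of a list of term norms. Their hard instance gives each term fresh qubits at each time step, so it does not fit on $n$ lattice sites.

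What, then, is the gate complexity of power-law interactions, and can local circuits attain it? We answer both questions. Set
$$\theta=\frac{d}{2\alpha-d}\quad(\alpha>d),\qquad\theta=1\quad(\alpha\le d).$$
We show that, for every $\alpha\ge0$ and $d\ge1$, both $G$ and $G_{\rm loc}$ equal
$$F=nt\min\{n,\ (n^2t/\varepsilon^2)^{\theta}\} \tag{1.2}$$
up to a factor $n^{o(1)}$. Thus subquadratic simulation is possible exactly when $\alpha>3d/2$, and geometric locality does not change the exponents.

The algorithm cuts the coupling matrix into blocks that double in side length away from the diagonal. Such partitions go back to Greengard and Rokhlin (1987) and Hackbusch (1999). Cai and Yuan (2012) used one to control a matrix with decaying entries block by block in the spectral norm, and Low et al. (2023) used one for Trotter steps. Our blocks need not be close to low rank. We keep the leading singular components of each block and sketch the remainder, as in the Hutch++ trace estimator of Meyer et al. (2021). The sketch is clipped inside the circuit, which gives it subgaussian tails.

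The lower bound is a counting argument in the style of Knill (1995). Its main task is to make the couplings at different times distinguishable using only $n$ qubits. For this we run a generator of four-wise independent signs as part of the dynamics.

Randomized simulation is closely related. Ouyang, White and Campbell (2020) and Hagan and Wiebe (2023) keep the large terms of a Hamiltonian and sample the small ones. Chen et al. (2021) bound the error of a single sampled product formula by a martingale argument, which we adapt. Combining these ideas points to the exponent in (1.2) for nonlocal circuits, although we know of no such statement in the literature. Sampled terms join distant sites, however, so that route does not directly give local circuits.

Section 2 constructs the algorithm. Section 3 states the optimality results and the tools behind them. Section 4 discusses their scope, and Section 5 contains the proofs.

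## 2. Block sketching

The construction first divides the couplings into blocks and then approximates the phase generated by each block. Below, $c$ and $C$ are positive constants that may depend on $\alpha,d,C_0$, and $n$ is assumed large. Subscripts indicate further dependence.

### 2.1. Construction of blocks

Consider the dyadic cubes of $\Lambda$. Two cubes of equal size *touch* if their positions in the grid of such cubes differ by at most one in every coordinate. A *block* is either

- a pair of distinct touching sites, or
- a pair of cubes that do not touch but whose parents touch.

Every pair of distinct sites lies in exactly one block. If the cubes $I,I'$ of a block have $m$ sites each, we call $m$ its *size*. Then $|x-y|\ge m^{1/d}$ for $x\in I$ and $y\in I'$, and some lattice walk of length $O(m)$ visits all sites of both cubes. Each cube belongs to at most $6^d$ blocks. Hence the blocks of a given size split into at most $2\cdot6^d$ classes, each consisting of disjoint blocks.

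Expand $H_j$ in Pauli operators. Up to a multiple of the identity,
$$H_j=K_0+K_1+\dots+K_\Gamma,\qquad\Gamma=O(\log n).$$
Here $K_0$ is a sum of one-qubit terms. Every other *layer* has the form
$$K=\sum_{(I,I')}\ \sum_{x\in I,\,y\in I'}A_{xy}\,\sigma^\mu_x\sigma^{\mu'}_y,$$
where $\mu,\mu'$ are fixed and the outer sum runs over one class. The real $m\times m$ matrix $A$ of a block satisfies
$$|A_{xy}|\le m^{-a},\qquad\|A\|_F\le m^{1-a}. \tag{2.1}$$
After one-qubit changes of basis, $K$ is diagonal. A block contributes $u^TAv$ to its eigenvalue, where $u\in\{\pm1\}^I$ and $v\in\{\pm1\}^{I'}$ are the spin values.

Layers are combined by a product formula.

**Lemma 1.** *For each even $p$ and each $N\ge1$, there is a product $V$ of at most $C_ptN\log n$ factors $e^{-i\tau K}$, with $K$ a layer and $|\tau|\le1/N$, such that, up to a global phase,*
$$\|V-U_H\|\le C_p\,nt(\log n)^{p+1}N^{-p}.$$

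### 2.2. Sketching the blocks

Fix an integer $k\le n$. In each factor of $V$, replace the function $u^TAv$ of each block by a function $\phi(u,v)$ defined as follows.

(a) *Small blocks are kept.* If $m\le k$, set $\phi(u,v)=u^TAv$.

(b) *Large blocks are sketched.* If $m>k$, write $A=A_k+B$, where $A_k$ consists of the $k$ leading terms of the singular value decomposition. Draw $\xi_1,\dots,\xi_k$ independently and uniformly from $\{\pm1\}^m$, and set
$$\phi(u,v)=u^TA_kv+\operatorname{clip}\Big(\frac1k\sum_{j=1}^k(u^TB\xi_j)(\xi_j^Tv)\Big). \tag{2.2}$$
Here $\operatorname{clip}$ is the projection onto $[-2\rho,2\rho]$, with $\rho=m^{2-a}/\sqrt k$.

The vectors $\xi_j$ are drawn independently for each block of each factor and are then written into the circuit. Since $\phi$ involves at most $2k$ products of linear forms, it is cheap to evaluate on the lattice.

**Lemma 2.** *Fix $C_1>0$ and let $|\tau|\le1$. A local unitary circuit with $O(mk\log^2n)$ gates implements $|u,v\rangle\mapsto e^{-i\tau\tilde\phi(u,v)}|u,v\rangle$, where $\max|\tilde\phi-\phi|\le n^{-C_1}$. The circuit returns all ancillas to $|0\rangle$.*

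Each factor of $V$ therefore costs $O(nk\log^2n)$ gates.

## 3. Optimality

We assume $\varepsilon\le\varepsilon_0$, for a sufficiently small constant $\varepsilon_0=\varepsilon_0(\alpha,d)$.

**Theorem 3.1.** *Let $F$ be given by (1.2). For all $\alpha\ge0$, $d\ge1$ and $\eta>0$,*
$$\frac{cF}{(\log n)^{C}}\le G\le G_{\rm loc}\le C_\eta n^\eta F.$$
*The upper bound is attained by block sketching. A randomized classical polynomial-time algorithm produces the circuit with probability at least $1-2^{-n}$.*

One may also sample a new circuit for each run and require only that the average channel have error at most $\varepsilon$. Let $R$ be the optimal worst-case expected gate count in this model, with classical sampling free of charge.

**Theorem 3.2.** *Let $F'=nt\min\{n,(nt/\varepsilon)^\theta\}$. For all $\alpha\ge0$, $d\ge1$ and $\eta>0$,*
$$\frac{cF'}{(\log n)^{C}}\le R\le C_\eta n^\eta F'.$$
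*If $\alpha\le d$ or $\alpha\ge3d/2$, local circuits attain the upper bound.*

For nonlocal circuits, the upper bound in Theorem 3.2 is essentially the cost of the method of Hagan and Wiebe (2023). The new parts of that theorem are the lower bound and the local construction.

**Remark 1.** The table gives some values at constant error, omitting factors $n^{o(1)}$. Every entry is capped at $n^2t$.

| $\alpha/d$ | Childs et al. (2021) | $G$ and $G_{\rm loc}$ | $R$ |
|---|---|---|---|
| $\le1$ | $n^2t$ | $n^2t$ | $n^2t$ |
| $3/2$ | $n^2t$ | $n^2t$ | $(nt)^{3/2}$ |
| $2$ | $n^2t$ | $n^{5/3}t^{4/3}$ | $(nt)^{4/3}$ |
| $3$ | $(nt)^{3/2}$ | $n^{7/5}t^{6/5}$ | $(nt)^{6/5}$ |

The proofs rest on three facts, stated below:

- The error of a sketched block is subgaussian, with a variance that decreases in $m$ when $a>3/2$.
- The errors of different factors add in quadrature, despite the unitaries between them.
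- The class $\mathcal H_\alpha$ contains exponentially many well-separated evolutions.

### 3.1. Error of one block

**Theorem 3.3.** *For a large block and fixed $u,v$, the error $X=\phi(u,v)-u^TAv$ satisfies*
$$|\mathbb EX|\le C\rho e^{-ck},\qquad \mathbb Ee^{\lambda(X-\mathbb EX)}\le e^{C\lambda^2\rho^2/k}\quad(\lambda\in\mathbb R).$$

A layer has at most $n/m$ blocks. If $a\ge3/2$ and $m>k$, the sum of their variance parameters is at most a constant times
$$\frac nm\cdot\frac{\rho^2}{k}=\frac{n\,m^{3-2a}}{k^2}\le nk^{1-2a}. \tag{3.1}$$

### 3.2. Concentration of the product

Let $V_1,\dots,V_Q$ be fixed unitaries on $n$ qubits, and let $\Delta_1,\dots,\Delta_Q$ be independent random Hermitian matrices. Suppose that each $\Delta_j$ is diagonal in a nonrandom orthonormal basis, which may depend on $j$. Suppose also that its diagonal entries have mean zero and variance at most $\nu_j$. Put $\nu=\sum_j\nu_j$ and
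$$V=V_Q\cdots V_1,\qquad W=V_Qe^{-i\Delta_Q}\cdots V_1e^{-i\Delta_1}.$$

**Theorem 3.4.** *(i) The average of the channel $W(\cdot)W^*$ is within $d_\diamond$-distance $\nu$ of $V(\cdot)V^*$.*

*(ii) Suppose in addition that each diagonal entry $X$ of $\Delta_j$ satisfies $\mathbb Ee^{\lambda X}\le e^{\lambda^2\nu_j/2}$ for all real $\lambda$. Then, with probability at least $1-2^{-n}$,*
$$\|W-V\|\le\nu/2+8\sqrt{n\nu}.$$

Part (i) is a form of the mixing lemma of Campbell (2017), and part (ii) is a subgaussian variant of the bound of Chen et al. (2021). The requirements $\nu\lesssim\varepsilon$ and $\nu\lesssim\varepsilon^2/n$ account for the difference between $F'$ and $F$.

### 3.3. A packing of evolutions

Let $b=\lceil\log_2(t+1)\rceil$.

**Theorem 3.5.** *There is a constant $c_1=c_1(\alpha,d)>0$ with the following property. Let $\omega>0$, and let $m$ be a power of $2^d$ such that*
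$$8b+2\le m\le\min\Big\{n,\ \Big(\frac{c_1t}{\omega^2b^{\alpha+4}}\Big)^\theta\Big\}, \tag{3.2}$$
*with $m=n$ if $\alpha<d$. Then there exist*

- *a family of at least $2^{M/8}$ elements of $\mathcal H_\alpha$, where $M\ge c\,nmt\,b^{-\alpha-4}$;*
- *a set of $n/2$ data qubits;*
- *a set $\mathcal W$ of basis states of the remaining qubits,*

*such that any two distinct members $H,H'$ of the family satisfy*
$$U_{H'}^*U_H|z,w\rangle=\exp\Big(-i\sum_xz_x\psi_x(w)\Big)|z,w\rangle,\qquad z\in\{\pm1\}^{n/2},\ w\in\mathcal W, \tag{3.3}$$
*for real functions $\psi_x$. Moreover, the set $\mathcal A(w)=\{x:\omega/8\le|\psi_x(w)|\le6\omega\}$ satisfies $\mathbb E|\mathcal A(w)|\ge2^{-10}n$ for uniform $w\in\mathcal W$.*

To turn a packing into a gate bound we count circuits.

**Lemma 3.** *The channels implemented by circuits with at most $s\ge1$ gates have an $\varepsilon/4$-net in $d_\diamond$ of cardinality at most $\exp(Cs\log((n+s)/\varepsilon))$.*

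## 4. Discussion

Theorems 3.1 and 3.2 determine the exponents of $n$, $t$ and $1/\varepsilon$. They leave a subpolynomial gap, which comes mainly from the product formula. The lower bounds concern arbitrary couplings. Structured couplings, such as an exact power law, can be much cheaper (Low et al., 2023).

For $t=1$ the hard Hamiltonians are time independent and diagonal. After rescaling, this shows that both theorems are also sharp for time-independent Hamiltonians whenever $t=n^{o(1)}$. At longer times our lower bound uses time dependence, as does that of Haah et al. (2021). Counting cannot remove this feature, because a time-independent Hamiltonian has only $O(n^2)$ parameters.

For $\alpha<d$, dropping the Kac factor and rescaling time turns $n^2t$ into the bound $n^{3-\alpha/d}t$ of Childs et al. (2021). That bound is therefore optimal for Hamiltonians that may change on their natural time scale $1/\kappa$.

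We do not know whether local circuits attain the randomized bound $F'$ when $d<\alpha<3d/2$.

## 5. Proofs

We begin with Theorems 3.3–3.5 and then deduce the main results. The three lemmas are proved last.

### 5.1. Proof of Theorem 3.3

By (2.1), $\|B\|\le\|A\|_F/\sqrt k\le\rho/m$. Hence $y=u^TBv$ satisfies $|y|\le\rho$.

Let $Y$ be the average inside the clip in (2.2). Its summands are independent and have mean $y$. Each is a product of two Rademacher sums, with subgaussian norms at most $C\sqrt m\|B\|$ and $C\sqrt m$. So each summand has subexponential norm at most $C\rho$. Bernstein's inequality (Vershynin, 2018, Sections 2.7–2.8) gives
$$\mathbb P(|Y-y|>\delta\rho)\le2\exp(-ck\min\{\delta,\delta^2\}),\qquad\delta>0.$$

Now $X=\operatorname{clip}(Y)-y$, so $|X|\le\min\{|Y-y|,3\rho\}$. Since $\min\{\delta,\delta^2\}\ge\delta^2/3$ for $\delta\le3$, we obtain
$$\mathbb P(|X|>\delta\rho)\le2\exp(-ck\delta^2/3)\qquad\text{for all }\delta>0.$$
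Thus $X$ has subgaussian norm at most $C\rho/\sqrt k$, which gives the bound on the moment generating function. Finally, $\mathbb EY=y$ implies
$$|\mathbb EX|\le\mathbb E(|Y|-2\rho)_+\le\mathbb E(|Y-y|-\rho)_+\le2\rho\int_1^\infty e^{-ck\delta}\,d\delta\le C\rho e^{-ck}.\qquad\square$$

### 5.2. Proof of Theorem 3.4

A centered variable $X$ satisfies $|\mathbb Ee^{-iX}-1|\le\mathbb EX^2/2$. Hence
$$\|\mathbb Ee^{-i\Delta_j}-I\|\le\nu_j/2. \tag{5.1}$$

(i) By independence and telescoping, $\|\mathbb EW-V\|\le\nu/2$. Put $E=W-V$. For any state $\varrho$, possibly entangled with a reference system,
$$\mathbb EW\varrho W^*-V\varrho V^*=\mathbb E[E\varrho E^*]+(\mathbb EE)\varrho V^*+V\varrho(\mathbb EE)^*.$$
Unitarity gives $E^*E=-V^*E-E^*V$, so the first term has trace norm at most $2\|\mathbb EE\|$. The right side therefore has trace norm at most $4\|\mathbb EE\|\le2\nu$.

(ii) Let $W_j$ be the product of the first $j$ factors $V_ie^{-i\Delta_i}$, with $W_0=I$, and let $P_j=V_Q\cdots V_j$. Then
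$$W-V=\sum_jP_j(e^{-i\Delta_j}-I)W_{j-1}.$$
Put $Y_j=e^{-i\Delta_j}-\mathbb Ee^{-i\Delta_j}$ and $Z_j=P_jY_jW_{j-1}$. By (5.1),
$$\|W-V\|\le\nu/2+\Big\|\sum_jZ_j\Big\|.$$

Write $\mathcal D(Z)=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}$. Given $\Delta_1,\dots,\Delta_{j-1}$, the matrix $\mathcal D(Z_j)$ is a fixed unitary conjugate of $\mathcal D(Y_j)$. The latter is a direct sum of $2\times2$ matrices $\mathcal D(y)$, where $y=e^{-iX}-\mathbb Ee^{-iX}$ and $X$ is a diagonal entry of $\Delta_j$.

If $X'$ is an independent copy of $X$, then $|y|\le\mathbb E[\,|X-X'|\mid X]$. We use $\mathbb Ey=0$, the inequality $e^s-s\le\cosh2s$ for $s\ge0$, and Jensen's inequality. For $\lambda>0$ they give
$$\|\mathbb Ee^{\lambda\mathcal D(y)}\|\le\mathbb E\big(e^{\lambda|y|}-\lambda|y|\big)\le\mathbb E\cosh\big(2\lambda(X-X')\big)\le e^{4\lambda^2\nu_j}.$$
Following Ahlswede and Winter (2002), apply the Golden–Thompson inequality once for each $j$, conditioning on the past. The result is
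$$\mathbb E\operatorname{tr}\exp\Big(\lambda\sum_j\mathcal D(Z_j)\Big)\le2^{n+1}e^{4\lambda^2\nu}.$$
The largest eigenvalue of $\mathcal D(Z)$ is $\|Z\|$. Markov's inequality with $\lambda=\sqrt{n/\nu}$ now shows that
$$\mathbb P\Big(\Big\|\sum_jZ_j\Big\|>8\sqrt{n\nu}\Big)\le2^{n+1}e^{-4n}\le2^{-n}.\qquad\square$$

### 5.3. Proof of Theorem 3.5

#### 5.3.1. Registers

Divide $\Lambda$ into dyadic cubes with $m$ sites, called *cells*. Order each cell along a nearest-neighbor path. Its first $m/2$ sites are data qubits.

Cut the second half of the path into as many *registers* of $(4b+1)\ell$ consecutive sites as fit, where
$$\ell=1\quad(\alpha\ge d),\qquad\ell=\lfloor n/(8b+2)\rfloor\quad(\alpha<d).$$
Each register consists of $4b$ *seed groups* and one *output group*, each with $\ell$ qubits. The number $q$ of output qubits in a cell is at least $m/(20b)$.

Let $\mathcal W$ consist of the basis states in which each seed group is all zeros or all ones, the output qubits are arbitrary, and unused sites are zero. Each register then stores a seed of $4b$ bits.

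Any two sites of a register may be coupled with strength $\lambda$, where $\lambda=(4b)^{-\alpha}$ if $\alpha\ge d$ and $\lambda=1/n$ if $\alpha<d$. In both cases $\lambda\ell\ge cb^{-\alpha-1}$.

To flip a group conditionally on a seed bit, we use a collective coupling, as in Tran et al. (2021). Apply
$$\lambda'\sum_{x\in\text{control}}\ \sum_{y\in\text{target}}|1\rangle\langle1|_x\otimes|-\rangle\langle-|_y$$
for $\lceil\pi/(\lambda\ell)\rceil$ unit intervals. Choose $\lambda'\le\lambda$ so that $\lambda'\ell$ times this duration equals $\pi$. Since $e^{-i\pi|-\rangle\langle-|}=\sigma^x$, every target qubit is flipped when the control group is all ones. Nothing happens when it is all zeros. This takes time $O(b^{\alpha+1})$, and all registers can be treated in parallel.

#### 5.3.2. The dynamics

We use the standard polynomial construction of four-wise independent signs; see Alon, Babai and Itai (1986). Identify a seed with $(e_0,e_1,e_2,e_3)\in\mathbb F_{2^b}^4$, in binary linear coordinates whose first bit is $\operatorname{Tr}(e_0+e_1+e_2+e_3)$. Let $\zeta$ generate $\mathbb F_{2^b}^*$.

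The map $S:e_i\mapsto\zeta^ie_i$ is invertible and linear over $\mathbb F_2$. By Gaussian elimination it is a product of $O(b^2)$ controlled flips. After $s$ applications of $S$, the first bit has sign
$$\chi_s=(-1)^{\operatorname{Tr}(e_0+e_1\zeta^s+e_2\zeta^{2s}+e_3\zeta^{3s})}.$$
The points $\zeta^s$, $0\le s<t$, are distinct. For a uniform seed, the signs $\chi_0,\dots,\chi_{t-1}$ are therefore unbiased and four-wise independent.

The evolution has $T$ rounds, indexed by $s=0,\dots,T-1$. Round $s$ has four steps.

1. In each register, flip the output group conditionally on the first seed bit.
2. For one unit interval, apply $\beta\sum J_{xys}\sigma^z_x\sigma^z_y$. The sum runs over data qubits $x$ and output qubits $y$ in a common cell, and $J_{xys}\in\{0,1\}$.
3. Undo step 1.
4. Apply $S$ to every seed.

A round lasts $t_0\le Cb^{\alpha+3}$ intervals. If $t\ge t_0$, take $T=\lfloor t/t_0\rfloor$. Otherwise take $T=1$, perform only step 2, and read $\chi_0$ as $1$ below. The Hamiltonian is zero during any remaining intervals. In both cases $qT\ge c\,mt\,b^{-\alpha-4}$.

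Set $\beta=\omega/\sqrt{qT}$. Within a cell, the class $\mathcal H_\alpha$ permits couplings of strength $m^{-\max\{a,1\}}$. Since $1/\theta=2\max\{a,1\}-1$, condition (3.2) with small $c_1$ ensures that $\beta$ is at most this value. So the evolution belongs to $\mathcal H_\alpha$.

Let $w_y\in\{\pm1\}$ be the initial spin of output qubit $y$, and let $\chi_s^{(y)}$ be the sign produced by its register. The evolution permutes $\mathcal W$ in a way that does not depend on $J$, and multiplies $|z,w\rangle$ by
$$\exp\Big(-i\beta\sum_xz_x\sum_{y,s}J_{xys}\,w_y\chi_s^{(y)}\Big).$$
For two arrays $J,J'$, this proves (3.3) with
$$\psi_x=\sum_yw_yf_{xy},\qquad f_{xy}=\beta\sum_s(J_{xys}-J'_{xys})\chi_s^{(y)}.$$

#### 5.3.3. Separation

The array $J$ has $M=nqT/2\ge c\,nmt\,b^{-\alpha-4}$ entries. By the Varshamov–Gilbert bound (Tsybakov, 2009, Lemma 2.9), there are at least $2^{M/8}$ binary arrays with pairwise Hamming distance at least $M/8$. These define the family.

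Fix two of them, and let $D_x\le qT$ be the number of differing entries with first index $x$. The indices with $D_x<qT/16$ contribute at most $M/16$ differences. Hence at least $n/32$ indices have $D_x\ge qT/16$. Fix such an $x$.

The signs $w_y$ are independent of one another and of the seeds. Four-wise independence gives
$$\mathbb E\psi_x^2=\beta^2D_x,\qquad\mathbb Ef_{xy}^4\le3(\mathbb Ef_{xy}^2)^2.$$
Conditioning on the seeds and then applying Minkowski's inequality yields
$$\mathbb E\psi_x^4\le3\,\mathbb E\Big(\sum_yf_{xy}^2\Big)^2\le9\beta^4D_x^2.$$
By the Paley–Zygmund inequality, $|\psi_x|\ge\beta\sqrt{D_x}/2$ with probability at least $1/16$. By Markov's inequality, $|\psi_x|>6\beta\sqrt{D_x}$ with probability at most $1/144$. Since $\omega/4\le\beta\sqrt{D_x}\le\omega$, we get $\mathbb P(x\in\mathcal A(w))\ge1/32$. Summing over the $n/32$ indices finishes the proof. $\square$

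### 5.4. Proof of Theorem 3.1

#### 5.4.1. Upper bound

Choose the order $p$ in Lemma 1 large in terms of $\eta$ and $C_0$. Some $N\le C_\eta n^{\eta/2}$ then makes the error of $V$ at most $\varepsilon/4$. The factors of $V$ satisfy $\sum\tau^2\le C_\eta t\log n$. For a large constant $C_2$ depending on $\eta$, take
$$k=\min\big\{n,\ \lceil(C_2n^2t\log n/\varepsilon^2)^\theta\rceil\big\}.$$
By Lemma 2, the circuit has $O_\eta(tNnk\log^3n)\le C_\eta n^\eta F$ gates. Choose $C_1$ so that the rounding errors sum to at most $\varepsilon/8$.

If $k=n$, no block is sketched and we are done. This covers all $a\le3/2$, because then $\theta\ge1/2$.

Suppose that $k<n$, so that $a>3/2$ and $k\ge n^\theta$. Let $\tilde K$ be the diagonal operator obtained by sketching a layer $K$. In their common eigenbasis,
$$e^{-i\tau\tilde K}=e^{-i\tau K}\,e^{-i\tau(\mathbb E\tilde K-K)}\,e^{-i\Delta},\qquad\Delta=\tau(\tilde K-\mathbb E\tilde K).$$
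By Theorem 3.3, $\|\mathbb E\tilde K-K\|\le Cn^3e^{-ck}$. There are only polynomially many factors, so deleting all the middle terms changes the product by at most $\varepsilon/8$.

Each diagonal entry of $\Delta$ is a sum of independent contributions from the blocks. By Theorem 3.3 and (3.1), the hypothesis of Theorem 3.4(ii) holds with
$$\nu\le C_\eta\,nt\,k^{1-2a}\log n. \tag{5.2}$$
Since $2a-1=1/\theta$, a large $C_2$ gives $\nu\le2^{-12}\varepsilon^2/n$. Hence $\|W-V\|\le\varepsilon/4$ with probability at least $1-2^{-n}$.

The total operator norm error is at most $\varepsilon$, up to a global phase, and this bounds $d_\diamond$. Producing the circuit requires only singular value decompositions and random signs.

#### 5.4.2. Lower bound

Take $\omega=2^{15}\varepsilon/n$, and let $m$ be the largest power of $2^d$ not exceeding the right side of (3.2). The ratio $t/b^{\alpha+4}$ is bounded below by a positive constant, and $b=O(\log n)$. So for large $n$ we have $m\ge8b+2$, and $m=n$ if $\alpha<d$. Theorem 3.5 applies and gives $M\ge cF/(\log n)^C$.

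Fix two members of the family, and choose $w$ with $|\mathcal A(w)|\ge2^{-10}n$. Start from a configuration $z$ with $z_x\psi_x(w)<0$ for all $x\in\mathcal A(w)$, and flip these spins one at a time. Each flip increases $\sum_xz_x\psi_x(w)$ by at least $\omega/4$ and at most $12\omega\le\varepsilon$. The total increase is at least $2^{-12}n\omega=8\varepsilon$. At some intermediate configuration $z'$, the increase $\delta$ therefore lies in $[8\varepsilon,9\varepsilon]$.

On the input $(|z,w\rangle+|z',w\rangle)/\sqrt2$, the two evolutions produce states at trace distance $\sin(\delta/2)>3\varepsilon$. Thus the family is $3\varepsilon$-separated in $d_\diamond$.

Every member is within $5\varepsilon/4$ of a point of the net in Lemma 3, taken with $s=\max\{G,1\}$. No point can serve two members. Hence
$$M\le Cs\log((n+s)/\varepsilon).$$
Since $M$ and $1/\varepsilon$ are polynomially bounded in $n$, it follows that $G\ge cM/\log n$. $\square$

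### 5.5. Proof of Theorem 3.2

#### 5.5.1. Upper bound

Keep $p$ and $N$ as above, and take
$$k=\min\big\{n,\ \lceil(C_2nt\log n/\varepsilon)^\theta\rceil\big\}.$$
If $a\le1$, then $k=n$ and nothing is sketched. If $a\ge3/2$, then (5.2) gives $\nu\le\varepsilon/4$, and we apply Theorem 3.4(i) in place of (ii). The circuits are local in both cases.

If $1<a<3/2$, sample terms instead. Keep every term of a small block. In a large block, keep each term independently with probability $(k/m)^{2a-1}$, and divide its coefficient by that probability. Each retained term costs one nonlocal gate. The expected number of terms in such a layer is at most
$$nm(k/m)^{2a-1}\le nk.$$
By (2.1), each diagonal entry of the layer error is centered and has variance at most
$$\frac nm\,m^{2-2a}\,(m/k)^{2a-1}=nk^{1-2a}.$$
So (5.2) again holds, and Theorem 3.4(i) applies.

#### 5.5.2. Lower bound

Take $\omega^2=2^{23}\varepsilon/n$ and choose $m$ maximal as before. For small $\varepsilon_0$, we again have $m=n$ when $\alpha<d$. Theorem 3.5 now gives $M\ge cF'/(\log n)^C$.

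Let $|\Phi\rangle$ be maximally entangled between $\operatorname{span}\{|z,w\rangle:w\in\mathcal W\}$ and a reference system, and put $|\Phi_H\rangle=U_H|\Phi\rangle$. Recall that $\cos s\le e^{-s^2/2}$ for $|s|\le\pi/2$. For distinct members of the family, (3.3) gives
$$|\langle\Phi_{H'}|\Phi_H\rangle|=\Big|\mathbb E_w\prod_x\cos\psi_x(w)\Big|\le\mathbb E_w\exp\big(-2^{16}\varepsilon\,|\mathcal A(w)|/n\big)\le1-32\varepsilon.$$
The last step uses $\varepsilon\le2^{-16}$ and $e^{-s}\le1-s/2$ on $[0,1]$. The states $\Phi_H$ are therefore more than $5\sqrt\varepsilon$ apart in trace distance.

Consider a random circuit for $H$ with expected size at most $R$ and error at most $\varepsilon$. On input $\Phi$, its infidelity with $\Phi_H$ has mean at most $\varepsilon$. By Markov's inequality, some realization has at most $3R$ gates and infidelity at most $3\varepsilon$. The output of that realization is within trace distance $\sqrt{3\varepsilon}$ of $\Phi_H$.

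Since $2\sqrt{3\varepsilon}+\varepsilon/2<5\sqrt\varepsilon$, different members give different points of the net in Lemma 3, taken with $s=\max\{3R,1\}$. As before, $R\ge cM/\log n$. $\square$

### 5.6. Proofs of the lemmas

**Proof of Lemma 1.** Use $N$ steps of the order-$p$ Suzuki formula on each unit interval. A step has $O_p(\Gamma)$ factors, with coefficients at most $1/N$ in absolute value. By the commutator bound of Childs et al. (2021), the error of one step is at most
$$C_pN^{-p-1}\sum_{\gamma_1,\dots,\gamma_{p+1}}\big\|[K_{\gamma_{p+1}},\dots,[K_{\gamma_2},K_{\gamma_1}]\dots]\big\|.$$
Expand the layers into one- and two-site terms. The terms meeting any one site have total norm at most $g=C\log n$.

A nested commutator of $j$ terms acts on at most $2j$ sites. Adding one more term therefore multiplies the bound on the sum by at most $4jg$. The sum is thus at most $4^pp!\,ng^{p+1}$. Adding the errors of the $tN$ steps proves the claim. $\square$

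**Proof of Lemma 2.** The function $\phi$ is a sum of at most $k$ products of a linear form in $u$ and a linear form in $v$, plus the clip of a second such sum. The second sum is absent for small blocks. All coefficients are polynomially bounded, and clipping is 1-Lipschitz. So $O(\log n)$ bits suffice for accuracy $n^{-C_1}$.

For each product, move two accumulators along a walk of length $O(m)$ that visits both cubes. At the first visit to a site, add its coefficient, with sign given by the spin, to the appropriate accumulator. At the end of the walk, add the product of the accumulators to one of two totals stored there. Then return along the walk and erase the accumulators. Each move or arithmetic operation uses $O(\log^2n)$ gates and $O(\log n)$ scratch qubits.

After all products have been added, compute $\tilde\phi$ from the two totals and apply $e^{-i\tau\tilde\phi}$ by one phase gate per bit. Finally, reverse the computation. The gate count is $O(mk\log^2n)$. Blocks are treated one after another, so the ancillas can be reused. $\square$

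**Proof of Lemma 3.** A circuit with $s$ gates touches at most $2s$ ancillas. After relabeling them, there are at most $(n+2s)^{2s}$ choices for the wiring.

Two-qubit channels lie in the unit ball, for the diamond norm, of a real space of dimension 256. They therefore have an $\varepsilon/(4s)$-net of channels with at most $(Cs/\varepsilon)^{256}$ elements. Replacing each gate by a nearest net point changes the circuit by at most $\varepsilon/4$. Multiplying the numbers of choices gives the bound. $\square$
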